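\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Comp}{\mathbb K}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\E}{\mathrm E}
\newcommand{\bK}{\mathbf K}
\newcommand{\Boot}{\mathcal B}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prim}{Prim}

\title{The $\K$-theoretical range of higher-rank graph algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

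\begin{document}

\begin{abstract}
We show that every Kirchberg algebra satisfying the UCT is stably isomorphic to the $C^*$-algebra of a row-finite $2$-graph. More generally, we characterize the purely infinite $C^*$-algebras with finitely many ideals that are stably isomorphic to $2$-graph algebras. We also determine which unital Kirchberg algebras come from finite higher-rank graphs without sources.
\end{abstract}

\maketitle

\section{Introduction}

Higher-rank graph algebras were introduced by Alex Kumjian and David Pask~\cite{KP} as a common generalization of graph $C^*$-algebras and of the higher-rank Cuntz--Krieger algebras of Robertson and Steger. They are nuclear and satisfy the UCT, so the simple purely infinite ones are classified by their $\K$-theory~\cite{Ki,Ph}. This leaves the problem of which $\K$-groups, and hence which algebras, occur.

In rank one the answer is well understood. Szyma\'nski~\cite{Sz} showed that a stable UCT Kirchberg algebra is a graph algebra exactly when its $\K_1$-group is free. Eilers, Katsura, Tomforde and West~\cite{EKTW} treated algebras with one non-trivial ideal. Arklint, Bentmann and Katsura~\cite{ABK} found the range of reduced filtered $\K$-theory on purely infinite graph algebras with finitely many ideals, and Bentmann~\cite{Be} characterized purely infinite Cuntz--Krieger algebras intrinsically.

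In higher rank, the computations of Robertson and Steger~\cite{RS} and of Evans~\cite{Ev} show that $\K_1$ may have torsion. The known models for general UCT Kirchberg algebras nevertheless go outside the class. Spielberg~\cite{Sp} glues $2$-graphs together along $1$-graphs, Katsura~\cite{Ka} uses topological graphs, and Ruiz, Sims and S{\o}rensen~\cite{RSS} use direct limits of $2$-graph algebras; see \cite{DPS,ES} for recent groupoid models of other kinds. To our knowledge, it has remained open whether a single higher-rank graph suffices.

Our first goal is to show that it does, already in rank two (Corollary~\ref{cor:simple}). Our second is to decide exactly which purely infinite algebras with finitely many ideals are stably isomorphic to $2$-graph algebras (Theorem~\ref{thm:main}). Besides separability, nuclearity and the UCT, there is one condition, which concerns $\K_0$-groups. It holds automatically in real rank zero. Purely infinite $2$-graph algebras need not have real rank zero~\cite{PSS}, and the theorem accounts for these as well.

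The plan of the proof is taken from~\cite{ABK}. There the invariant is presented by an integer matrix that is block triangular over the primitive ideal space, with the vanishing of exponential maps allowing the data at the individual points to be assembled. The entries are made non-negative without changing $\K$-theory, and the pattern of non-zero blocks then dictates the ideal lattice. We replace the matrix by a block triangular complex of length two, and use the kind of homological algebra found in~\cite{MN,BM} to see that the complex determines the algebra. Two further steps are needed. Lemma~\ref{lem:koszul} turns any such complex into the Koszul complex of two commuting matrices. Lemma~\ref{lem:positive} makes both matrices non-negative while keeping them commuting. It hides negative entries under a dominant positive summand, in the spirit of realization arguments in symbolic dynamics~\cite{BH}.

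We end with finite graphs of arbitrary rank, keeping track of the class of the unit. The two $\K$-groups then have the same finite rank, see~\cite{RS,Ev}. For graphs of rank at least two, we show that there are exactly two more restrictions: the $\K$-groups cannot have rank one, and if they are finite they have the same order (Theorem~\ref{thm:finite}). Equality of the orders was observed for a particular family of $2$-graphs by Pask, Raeburn and Weaver~\cite{PRW}.

\section{Preliminaries}

All $C^*$-algebras are separable. The free abelian group on a set $V$ is written $\Z^{(V)}$. Its elements are row vectors, on which row-finite matrices act from the right.

Let $a_1,a_2$ be commuting endomorphisms of an abelian group $N$, and put $s_i=a_i-1$. The \emph{Koszul complex} $\Kos(N)$ is
\[
N\xrightarrow{\ n\mapsto(s_2(n),-s_1(n))\ }N^2\xrightarrow{\ (m,n)\mapsto s_1(m)+s_2(n)\ }N,
\]
in degrees $2,1,0$. Its homology is annihilated by $s_1$ and $s_2$. In particular, it is exact if $a_2=2a_1$, since then $s_2-2s_1=1$. For $k$ commuting endomorphisms, $\Kos(N)$ is the usual Koszul complex of $s_1,\dots,s_k$.

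\subsection{Finite spaces}
Fix a finite $T_0$-space $X$, and write $x\le y$ if $x\in\overline{\{y\}}$. The open sets are the upward closed sets. We put $U_x=\{y\mid y\ge x\}$ and $U_x'=U_x\setminus\{x\}$; both are open.

An \emph{$X$-module} is a covariant functor from the open subsets of $X$, ordered by inclusion, to abelian groups. Homology and Koszul complexes of $X$-modules are formed on each open set. An \emph{$X$-set} is a countable set $V$ with a map $\psi\colon V\to X$. It defines a \emph{free} $X$-module $\Z[V]$ by $\Z[V](U)=\Z^{(\psi^{-1}(U))}$, and
\[
\Hom(\Z[V],L)=\prod_{v\in V}L(U_{\psi(v)})
\]
for every $X$-module $L$. Thus the homomorphisms between free $X$-modules are the row-finite matrices $a$ with $a(v,w)=0$ unless $\psi(v)\le\psi(w)$.

\subsection{$C^*$-algebras over finite spaces}
A $C^*$-algebra \emph{over $X$} has ideals $A(U)$, for $U$ open, such that $U\mapsto A(U)$ preserves infima and suprema. It is \emph{tight} if this map is a bijection onto the set of all ideals. For open sets $U'\subseteq U$ we put $A(U\setminus U')=A(U)/A(U')$. The algebras $A(x)=A(\{x\})$ are the \emph{fibres}. We write $i$ and $r$ for the maps on $\K$-theory induced by ideal inclusions and quotient maps, and $\bK_j(A)$ for the $X$-module $U\mapsto\K_j(A(U))$. For an $X$-set $V$, the algebra $c_0(V)$ lies over $X$ and has $\bK_0(c_0(V))=\Z[V]$.

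We work in the category $\E(X)$ of Dadarlat and Meyer~\cite{DM}. Let $\Boot$ be the class of objects $A$ for which every $A(U)$ lies in the bootstrap class of $\E$-theory. It is closed under suspensions and cones, and contains the nuclear algebras whose fibres satisfy the UCT. We use the following results.

\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} The category $\E(X)$ is triangulated, its translation is the suspension $S$, and $S^2\cong\mathrm{id}$. Extensions over $X$ give exact triangles, and Morita equivalences over $X$ give isomorphisms. The functors $A\mapsto\K_*(A(Y))$ are homological, and the six-term sequences relating them are natural \cite[\S2]{DM}.
\item\label{E2} The natural map $\E(X;c_0(V),B)\to\Hom(\Z[V],\bK_0(B))$ is bijective for all $X$-sets $V$ and all $B$ \cite[\S\S2, 4]{DM}.
\item\label{E3} A morphism between objects of $\Boot$ is invertible if it induces isomorphisms on $\bK_0$ and $\bK_1$ \cite[\S\S3, 4]{DM}.
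\item\label{E4} If $A$ and $B$ are stable and tight over $X$, have UCT Kirchberg algebras as fibres, and are isomorphic in $\E(X)$, then $A\cong B$.
\end{enumerate}

The last statement is Kirchberg's classification theorem \cite{Ki,Ga}, which says that $\KK(X)$-equivalent tight, stable, nuclear, $\mathcal O_\infty$-stable algebras are isomorphic. Indeed, $A$ and $B$ are nuclear and $\mathcal O_\infty$-stable because both properties pass to extensions~\cite{TW}. They lie in the bootstrap class of $\KK(X)$ by \cite[\S4]{MN}, and on that class $\KK(X)$ agrees with $\E(X)$ \cite[\S5]{DM}.

\subsection{Higher-rank graph algebras}
We follow the conventions of~\cite{KP}. \emph{All $k$-graphs are countable, row-finite and without sources.} The coordinate matrices of $\Lambda$ are given by $M_i(v,w)=|v\Lambda^{e_i}w|$, the number of edges of colour $i$ with range $v$ and source $w$. They commute, and $\Kos(\Z^{(\Lambda^0)})$ always refers to them.

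A set $W\subseteq\Lambda^0$ is \emph{hereditary} if $v\in W$ and $M_i(v,w)\ne0$ imply $w\in W$. It is \emph{saturated} if it contains every $v$ for which the $v$th row of some $M_i$ is supported in $W$. An infinite path is \emph{aperiodic} if its shifts are pairwise distinct.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Let a graph have edges of colours $1$ and $2$. Any range- and source-preserving bijection from the paths coloured $12$ to the paths coloured $21$ is the factorization rule of a $2$-graph \cite[\S6]{KP}.
\item\label{G2} The gauge-invariant ideals of $C^*(\Lambda)$ correspond bijectively to the saturated hereditary sets, by $W\mapsto I_W=\langle p_v\mid v\in W\rangle$. For $W'\subseteq W$, the paths with both ends in $W\setminus W'$ form a $k$-graph whose algebra is a full corner of $I_W/I_{W'}$. If, for every such $W$, each vertex outside $W$ is the range of an aperiodic infinite path avoiding $W$, then all ideals are gauge-invariant \cite[\S5]{RSY}.
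\item\label{G3} The algebra $C^*(\Lambda)$ is nuclear and satisfies the UCT \cite[\S5]{KP}. It is a Kirchberg algebra if $\Lambda$ is strongly connected, every vertex is the range of an aperiodic infinite path, and every $p_v$ is infinite \cite[\S5]{BCS}.
\item\label{G4} The crossed product $D=C^*(\Lambda)\rtimes\T^k$ by the gauge action is the algebra of the skew product $\Lambda\times_d\Z^k$, and is AF \cite[\S5]{KP}. The assignment $[p_{(v,n)}]\mapsto vM_1^{-n_1}\cdots M_k^{-n_k}$ identifies $\K_0(D)$ with the localization $\Z^{(\Lambda^0)}[M_1^{-1},\dots,M_k^{-1}]$. Suitable generators $\alpha_1,\dots,\alpha_k$ of the dual action act as $M_1,\dots,M_k$ \cite{Ev}.
\item\label{G5} There is a homological spectral sequence, $2$-periodic in $q$, converging to $\K_{p+q}(C^*(\Lambda))$, with $E^2_{pq}=H_p(\Kos(\Z^{(\Lambda^0)}))$ for even $q$ and $E^2_{pq}=0$ for odd $q$. For $k=2$ it gives $\K_0\cong H_0\oplus H_2$ and $\K_1\cong H_1$. If moreover $\Lambda^0$ is finite, then $[1]$ corresponds to the class of $\sum_v v$ in $H_0$ \cite{Ev}.
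\end{enumerate}

\section{Even resolutions}

This section introduces the complexes that take the place of the triangular matrices of~\cite{ABK}, and gives a criterion for their existence.

\begin{definition}
An algebra $D$ over $X$ is \emph{even} if $\K_1(D(x))=0$ for all $x$. By the six-term sequences, $\K_1(D(Y))$ then vanishes for all locally closed $Y$. An \emph{even resolution} of $A$ is a pair of exact triangles
\[
D_2\to D_1\to A'\to SD_2,\qquad A'\to D_0\to A\to SA'
\]
with $D_0,D_1,D_2$ even. It is \emph{free} if each $D_j$ is $c_0(V_j)$ for an $X$-set $V_j$. Its \emph{complex} over $Y$ is
\[
L(Y)=\bigl(\K_0(D_2(Y))\to\K_0(D_1(Y))\to\K_0(D_0(Y))\bigr),
\]
where the second map passes through $A'$. Letting $Y$ run over the open sets, we get a complex $L$ of $X$-modules.
\end{definition}

\begin{lemma}\label{lem:K}
An even resolution of $A$ gives isomorphisms $\K_1(A(Y))\cong H_1(L(Y))$ and exact sequences
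\[
0\to H_0(L(Y))\to\K_0(A(Y))\to H_2(L(Y))\to0.
\]
They are natural for the maps $i$ and $r$ and for morphisms of the two triangles.
\end{lemma}

\begin{proof}
The first triangle identifies $\K_1(A'(Y))$ and $\K_0(A'(Y))$ with the kernel and cokernel of $L_2(Y)\to L_1(Y)$. Insert this in the exact sequence
\[
0\to\K_1(A(Y))\to\K_0(A'(Y))\to L_0(Y)\to\K_0(A(Y))\to\K_1(A'(Y))\to0
\]
of the second triangle.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $A,B\in\Boot$. Suppose that $A$ has a free even resolution with complex $P$, and that $B$ has an even resolution with complex $L$. If there is a quasi-isomorphism $f\colon P\to L$, then $A\cong B$ in $\E(X)$.
\end{lemma}

\begin{proof}
Write $D_j,A'$ and $\tilde D_j,B'$ for the terms of the two resolutions. By \ref{E2}, each $f_j$ lifts to a morphism $\phi_j\colon D_j\to\tilde D_j$, and the square formed by $\phi_2$ and $\phi_1$ commutes. Complete it to a morphism of the first triangles by $\phi'\colon A'\to B'$.

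Consider the composites $A'\to D_0\to\tilde D_0$ and $A'\to B'\to\tilde D_0$. Since $f$ is a chain map, \ref{E2} shows that they agree on $D_1$. Their difference therefore factors through a morphism $SD_2\to\tilde D_0$. Such morphisms form the group $\Hom(P_2,\bK_1(\tilde D_0))=0$, so the composites are equal.

Hence $(\phi',\phi_0)$ extends to a morphism of the second triangles by some $\phi\colon A\to B$. By Lemma~\ref{lem:K} and the Five Lemma, $\phi$ induces isomorphisms on $\bK_0$ and $\bK_1$. Now apply \ref{E3}.
\end{proof}

The next definition is modelled on the subgroups that vertex projections generate in the $\K_0$-groups of the ideals of a $2$-graph algebra.

\begin{definition}\label{def:system}
A \emph{vertex system} for an algebra $A$ over $X$ is a family of subgroups $G_x\subseteq\K_0(A(U_x))$ such that, for all $x\in X$,
\begin{enumerate}[label=(\alph*)]
\item the group $\K_0(A(x))/r(G_x)$ is free;
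\item the preimage of $G_x$ in $\K_0(A(U_x'))$ equals $\sum_{y>x}i(G_y)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:rrzero}
If $A$ has real rank zero, then the groups $G_x=\K_0(A(U_x))$ form a vertex system.
\end{lemma}

\begin{proof}
The maps $r$ are surjective on $\K_0$ by \cite[Theorem~3.14]{BP}, which gives (a). By \cite[Lemma~3.9]{ABK}, the map $\bigoplus_j\K_0(A(U_j))\to\K_0(A(\bigcup_jU_j))$ is surjective for every family of open sets $U_j$. For the family $(U_y)_{y>x}$ this is (b).
\end{proof}

\begin{proposition}\label{prop:resolution}
If $A\in\Boot$ has a vertex system, then it has a free even resolution.
\end{proposition}

\begin{proof}
Let $V_0$ be the $X$-set whose fibre over $x$ is a generating set of $G_x$. By \ref{E2}, the generators define a morphism $c_0(V_0)\to A$. Embed it in an exact triangle $A'\to c_0(V_0)\to A\to SA'$. Then, naturally in $Y$,
\[
\K_1(A'(Y))\cong\K_0(A(Y))/G(Y),
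\]
where $G(Y)$ is the image of $\K_0(c_0(V_0)(Y))$. Condition (b) implies $i(G_y)\subseteq G_x$ for $y>x$, so
\[
G(U_x)=G_x,\qquad G(U_x')=\sum_{y>x}i(G_y),\qquad G(\{x\})=r(G_x).
\]
Thus (a) says that $\K_1(A'(x))$ is free, and (b) says that $\K_1(A'(U_x'))\to\K_1(A'(U_x))$ is injective. The exponential map into $\K_1(A'(U_x'))$ therefore vanishes, and $\K_0(A'(U_x))\to\K_0(A'(x))$ is surjective.

Let $V_1$ be the $X$-set whose fibre over $x$ is a generating set of $\K_0(A'(U_x))$, and form the resulting triangle $A''\to c_0(V_1)\to A'\to SA''$. By the surjectivity just proved, $c_0(V_1)\to A'$ is surjective on $\K_0$ of every fibre. Hence $A''$ is even. The exact sequence
\[
0\to\K_1(A'(x))\to\K_0(A''(x))\to\K_0(c_0(V_1)(x))
\]
exhibits $\K_0(A''(x))$ as an extension of free groups, so it is free.

For each $x$, choose a basis of $\K_0(A''(x))$. As $A''$ is even, the basis lifts to $\K_0(A''(U_x))$. The lifts give an $X$-set $V_2$ and a morphism $c_0(V_2)\to A''$. It is an isomorphism on the $\K$-theory of all fibres, and hence, by the Five Lemma, on $\bK_0$ and $\bK_1$. Since $A''\in\Boot$, it is invertible by \ref{E3}.
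\end{proof}

\section{Range of $2$-graph algebras}

We first attach an even resolution to a $2$-graph algebra. We then derive the necessary conditions, and finally construct $2$-graphs with a prescribed complex.

\subsection{Calculating a resolution of a $2$-graph algebra}
Let $\Lambda$ be a $2$-graph such that $C^*(\Lambda)$ is tight over $X$. The divisible group $\T^2$ acts trivially on any finite set, so all ideals are gauge-invariant. By \ref{G2}, each open set $U$ corresponds to a saturated hereditary set $\Lambda^0_U$. For $Y=U\setminus U'$ put $\Lambda_Y^0=\Lambda^0_U\setminus\Lambda^0_{U'}$. The group $\Z^{(\Lambda_Y^0)}$ inherits the coordinate matrices as a subquotient of $\Z^{(\Lambda^0)}$.

The AF algebra $D=C^*(\Lambda)\rtimes\T^2$ lies over $X$ by $D(U)=C^*(\Lambda)(U)\rtimes\T^2$. The following lemma is an ideal-related form of the filtration behind \ref{G5}; compare \cite{Ba}.

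\begin{lemma}\label{lem:graphres}
The algebra $C^*(\Lambda)$ has an even resolution with $L(Y)\cong\Kos(\K_0(D(Y)))$. There are quasi-isomorphisms $\Kos(\Z^{(\Lambda^0_Y)})\to L(Y)$. Both statements are natural in $Y$.
\end{lemma}

\begin{proof}
Consider the mapping torus
\[
T=\{f\in C_b(\R^2,D)\mid f(t+n)=\alpha_n(f(t))\text{ for all }t\in\R^2,\ n\in\Z^2\},
\]
an algebra over $X$ on which $\R^2$ acts by translation. By Green's imprimitivity theorem~\cite{Gr} and Takai duality, $T\rtimes\R^2$, $D\rtimes\Z^2$ and $C^*(\Lambda)$ are Morita equivalent. These equivalences respect invariant ideals, so they are equivalences over $X$.

For $B=T$ and $B=T\rtimes\R$, the Wiener--Hopf extension of $B\rtimes\R$ by $B\otimes\Comp$ is an extension over $X$. Its boundary maps are isomorphisms on every open set~\cite{Ri}. The algebras involved lie in $\Boot$, since the nuclear UCT class is closed under crossed products by $\R$. Two applications of \ref{E3} now give $T\cong C^*(\Lambda)$ in $\E(X)$.

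Let $T'$ be the quotient of $T$ obtained by restricting to the grid $(\R\times\Z)\cup(\Z\times\R)$. The extensions
\[
0\to SD\oplus SD\to T'\to D\to0,\qquad 0\to S^2D\to T\to T'\to0
\]
yield exact triangles
\[
S^2D\to S^2D\oplus S^2D\to ST'\to SD,\qquad ST'\to S^2D\to T\to T'.
\]
This is an even resolution of $T$. Its complex is the cellular cochain complex of the torus with local coefficients in $\K_0(D(Y))$. Up to signs, the differentials are
\[
n\mapsto((\alpha_1-1)n,(\alpha_2-1)n),\qquad(m,n)\mapsto(\alpha_2-1)m-(\alpha_1-1)n.
\]
After interchanging the middle summands and adjusting signs, this is the Koszul complex.

By \ref{G2} and \ref{G4}, $\K_0(D(Y))$ is naturally the localization of $\Z^{(\Lambda^0_Y)}$ at $M_1$ and $M_2$. Localization is exact, and $M_1,M_2$ act as the identity on Koszul homology. So the localization map induces a quasi-isomorphism.
\end{proof}

\subsection{Range for algebras with finitely many ideals}

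\begin{proposition}\label{prop:necessary}
Let $\Lambda$ be a $2$-graph such that $A=C^*(\Lambda)$ is tight over $X$. Then $A$ is nuclear, its fibres satisfy the UCT, and it has a vertex system.
\end{proposition}

\begin{proof}
The first two claims follow from \ref{G2} and \ref{G3}. Take the resolution of Lemma~\ref{lem:graphres}, let $G(Y)$ be the image of $L_0(Y)=\K_0(D(Y))$ in $\K_0(A(Y))$, and put $G_x=G(U_x)$. By Lemma~\ref{lem:K},
\[
\K_0(A(Y))/G(Y)\cong H_2(L(Y))\subseteq\K_0(D(Y)).
\]
This group is free, since by Lemma~\ref{lem:graphres} it is isomorphic to a subgroup of $\Z^{(\Lambda^0_Y)}$. As $D$ is AF, the sequence
\[
0\to\K_0(D(U_x'))\to\K_0(D(U_x))\to\K_0(D(x))\to0
\]
is exact. Surjectivity on the right gives $r(G_x)=G(\{x\})$, and hence (a). Injectivity on the left shows that $H_2(L(U'_x))\to H_2(L(U_x))$ is injective, so the preimage of $G_x$ is $G(U_x')$. Lemma~\ref{lem:rrzero}, applied to $D$, gives $G(U_x')=\sum_{y>x}i(G_y)$. This proves (b).
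\end{proof}

For the converse, we begin by producing commuting integer matrices.

\begin{lemma}\label{lem:koszul}
Let $P=(P_2\xrightarrow{d_2}P_1\xrightarrow{d_1}P_0)$ be a complex of free $X$-modules. There are an $X$-set $V$ with all fibres infinite, commuting endomorphisms $a_1,a_2$ of $\Z[V]$, and a quasi-isomorphism $P\to\Kos(\Z[V])$.
\end{lemma}

\begin{proof}
Let $N=\bigoplus_{(m,n)\in\Z^2}N_{m,n}$, where
\[
N_{m,n}=\begin{cases}
P_2& m<0,\ n<0,\\
P_1& m<0,\ n\ge0,\\
P_0& m\ge0,\ n\ge0,\\
0& m\ge0,\ n<0.
\end{cases}
\]
This is a free $X$-module. Define $s_1\colon N_{m,n}\to N_{m+1,n}$ and $s_2\colon N_{m,n}\to N_{m,n+1}$ as follows. Within a quadrant they are the identity. From the first listed quadrant to the second they are $d_2$, and from the second to the third they are $d_1$. All other maps are zero.

Consider the unit square with lower left corner $(m,n)$. If $m\ne-1$, its horizontal maps are identities and its vertical maps are equal. If $n\ne-1$, the same holds with the directions interchanged. In both cases the square commutes and its total complex is exact. The remaining square, at $(-1,-1)$, commutes because $d_1\circ d_2=0$, and its total complex is $P$.

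Thus $a_1=1+s_1$ and $a_2=1+s_2$ commute. The complex $\Kos(N)$ is the direct sum of the total complexes of all unit squares, so the inclusion of $P$ is a quasi-isomorphism. To make the fibres infinite, adjoin infinitely many generators over each point, with $a_1=a_2=0$ on them. This adds an exact summand to the Koszul complex.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $V$ be an $X$-set with non-empty fibres, and let $a_1,a_2$ be commuting endomorphisms of $\Z[V]$. There is a $2$-graph $\Lambda$ with $\Lambda^0=V\times\{1,2,3\}$, an $X$-set through the first coordinate, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The ideals $I_{\psi^{-1}(U)}$ make $C^*(\Lambda)$ tight over $X$, and its fibres are UCT Kirchberg algebras.
\item Let $q\colon\Z[\Lambda^0]\to\Z[V]$ send $(v,1),(v,2),(v,3)$ to $2v,-v,0$. Then $q$ has a section, and both maps intertwine $M_i$ with $a_i$ and induce quasi-isomorphisms of Koszul complexes.
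\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate each fibre of $V$. Let $\Gamma\subseteq V\times V$ consist of the diagonal, the supports of $a_1$ and $a_2$, all pairs of consecutive elements of a fibre in either order, and the pairs $(v_x,v_y)$ for $x<y$, where $v_x$ is the first element over $x$. Then $\Gamma$ has finite rows, and its transitive closure is $\{(v,w)\mid\psi(v)\le\psi(w)\}$. Define
\[
c(v,w)=2+2|a_1(v,w)|+2|a_2(v,w)|\quad\text{for }(v,w)\in\Gamma,
\]
and $c(v,w)=0$ otherwise. Put
\[
u=\begin{pmatrix}2\\-1\\0\end{pmatrix},\qquad
\omega=\begin{pmatrix}0&-1&1\end{pmatrix},\qquad
J=\begin{pmatrix}1&2&1\\1&2&1\\1&2&1\end{pmatrix}.
\]
Then $\omega u=1$, $Ju=0$ and $\omega J=0$. So $\epsilon=u\omega$ is an idempotent with $\epsilon J=J\epsilon=0$, and its entries have absolute value at most $2$. Set
\[
M_1=c\otimes J+a_1\otimes\epsilon,\qquad M_2=2c\otimes J+a_2\otimes\epsilon.
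\]
These matrices are row-finite, and
\[
M_1M_2=2c^2\otimes J^2+a_1a_2\otimes\epsilon=M_2M_1.
\]
Their entries at $((v,j),(w,j'))$ are at least $2$ if $(v,w)\in\Gamma$, and are zero otherwise.

The map $q$ is right multiplication by $1\otimes u$, and right multiplication by $1\otimes\omega$ is a section. Both intertwine $M_i$ with $a_i$, because $Ju=0$, $\epsilon u=u$, $\omega J=0$ and $\omega\epsilon=\omega$. On $\ker q$ the terms $a_i\otimes\epsilon$ vanish. There we have $M_2=2M_1$, so $\Kos(\ker q)$ is exact. This gives (2) for any $2$-graph with coordinate matrices $M_1,M_2$.

Form the two-coloured graph with these matrices. At each vertex choose distinct loops $e_0,e_1$ of colour $1$ and $f_0,f_1$ of colour $2$, and match $e_jf_l$ with $f_le_j$ for $j,l\in\{0,1\}$. Since $M_1M_2=M_2M_1$ has finite entries, this matching extends to a bijection as in \ref{G1}. Let $\Lambda$ be the resulting $2$-graph.

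Let $(t_n)_{n\ge0}$ be a sequence in $\{0,1\}$ that is not eventually periodic. At each vertex there is an infinite path whose edges at position $(m,n)$ are $e_{t_m}$ and $f_{t_n}$. It is aperiodic and visits no other vertex. So all ideals of $C^*(\Lambda)$ are gauge-invariant by \ref{G2}.

Because of the loops, every set of vertices is saturated. By the choice of $\Gamma$, the hereditary sets are exactly the sets $\psi^{-1}(U)$ with $U$ open. Hence $C^*(\Lambda)$ is tight over $X$. The fibre at $x$ is Morita equivalent to the algebra of the $2$-graph on $\psi^{-1}(x)$. This $2$-graph is strongly connected and contains the aperiodic paths above, and the loops $e_0,e_1$ make its vertex projections infinite. By \ref{G3}, the fibre is a UCT Kirchberg algebra.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a non-zero separable purely infinite $C^*$-algebra with finitely many ideals, regarded as a tight algebra over $X=\Prim(A)$. The following are equivalent:
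\begin{enumerate}[label=\textup{(\arabic*)}]
\item $A\otimes\Comp\cong C^*(\Lambda)$ for some $2$-graph $\Lambda$;
\item $A$ is stably isomorphic to a $2$-graph algebra;
\item $A$ is nuclear, its simple subquotients satisfy the UCT, and it has a vertex system.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). The conditions in (3) are invariant under stable isomorphism, so (2) implies (3) by Proposition~\ref{prop:necessary}.

Assume (3). By Proposition~\ref{prop:resolution}, $A$ has a free even resolution; let $P$ be its complex. Apply Lemma~\ref{lem:koszul} to $P$, and then Lemma~\ref{lem:positive}, to get a $2$-graph $\Lambda$. With $L$ as in Lemma~\ref{lem:graphres}, we have quasi-isomorphisms
\[
P\to\Kos(\Z[V])\to\Kos(\Z[\Lambda^0])\to L.
\]
By Lemma~\ref{lem:compare}, $A\cong C^*(\Lambda)$ in $\E(X)$. Pure infiniteness passes to ideals and quotients~\cite{KR}, so both algebras have UCT Kirchberg algebras as fibres. Thus $A\otimes\Comp\cong C^*(\Lambda)\otimes\Comp$ by \ref{E4}.

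Every non-zero quotient of $C^*(\Lambda)$ is the algebra of a $2$-graph with infinitely many vertices, and so is non-unital. A separable purely infinite algebra without non-zero unital quotients is stable \cite[Theorem~4.24]{KR}. Hence $C^*(\Lambda)$ is stable, and (1) follows.
\end{proof}

\begin{corollary}\label{cor:rrzero}
Let $A\ne0$ be separable, nuclear, stable and purely infinite, with real rank zero and finitely many ideals. Then $A$ is a $2$-graph algebra if and only if its simple subquotients satisfy the UCT.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:rrzero}.
\end{proof}

\begin{corollary}\label{cor:simple}
Every pair of countable abelian groups is the $\K$-theory of a simple purely infinite $2$-graph algebra. Every UCT Kirchberg algebra is stably isomorphic to a $2$-graph algebra, and every stable one is isomorphic to a $2$-graph algebra.
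\end{corollary}

\begin{proof}
We give an argument that does not use $\E(X)$. Let $X$ be a point. Let $P$ be the direct sum of a free resolution of the first group in degrees $1,0$ and a free resolution of the second group in degrees $2,1$. By Lemmas \ref{lem:koszul} and~\ref{lem:positive} and by \ref{G5}, there is a $2$-graph whose algebra is a UCT Kirchberg algebra with the given $\K$-groups. It is non-unital, hence stable. The Kirchberg--Phillips theorem \cite{Ki,Ph} gives the rest.
\end{proof}

\begin{corollary}\label{cor:oneideal}
Let $A$ have exactly one non-trivial ideal $I$, and let $I$ and $A/I$ be UCT Kirchberg algebras. Then $A$ is stably isomorphic to a $2$-graph algebra if and only if the exponential map $\K_0(A/I)\to\K_1(I)$ factors through a free abelian group.
\end{corollary}

\begin{proof}
The algebra $A$ is nuclear and purely infinite~\cite{KR}, and $\Prim(A)=\{x<y\}$ with $A(y)=I$. Given a vertex system, the exponential map factors through the free group $\K_0(A/I)/r(G_x)$. Conversely, suppose that it factors through a homomorphism $h$ from $\K_0(A/I)$ to a free group. Then $\ker h\subseteq r(\K_0(A))$ by exactness, so $G_y=\K_0(I)$ and $G_x=r^{-1}(\ker h)$ form a vertex system.
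\end{proof}

By~\cite{Ro}, there is such an extension whose exponential map is the identity of $\Z/2$. So real rank zero cannot be omitted from Corollary~\ref{cor:rrzero}.

\section{Unital higher-rank graph algebras}

The algebra $C^*(\Lambda)$ is unital exactly when $\Lambda^0$ is finite; we then call $\Lambda$ \emph{finite}. Lemma~\ref{lem:positive} preserves finiteness, but Lemma~\ref{lem:koszul} does not, and obstructions now appear.

\begin{proposition}\label{prop:finite}
Let $\Lambda$ be a finite $k$-graph with $k\ge2$. The groups $\K_0(C^*(\Lambda))$ and $\K_1(C^*(\Lambda))$ are finitely generated and have the same rank $\rho$. Moreover $\rho\ne1$, and if $\rho=0$, then they have the same order.
\end{proposition}

\begin{proof}
Finite generation follows from \ref{G5}. With $D$ as in \ref{G4}, let $D\rtimes\Z^j$ be the crossed product by $\alpha_1,\dots,\alpha_j$, and put $W_j^n=\K_n(D\rtimes\Z^j)\otimes\Q$ for $n\in\Z/2$. Then $W_k^n\cong\K_n(C^*(\Lambda))\otimes\Q$. The Pimsner--Voiculescu sequence gives exact sequences
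\begin{equation}\label{eq:PV}
0\to\coker(\alpha_{j+1}-1\mid W_j^n)\to W_{j+1}^n\to\ker(\alpha_{j+1}-1\mid W_j^{n+1})\to0,
\end{equation}
equivariant for $\alpha_{j+2},\dots,\alpha_k$. By induction, all these spaces are finite-dimensional.

If an endomorphism of a finite-dimensional space commutes with $\alpha_k$, then $\alpha_k$ has the same characteristic polynomial on its kernel and its cokernel. By \eqref{eq:PV} for $j=k-2$, the map $\alpha_k$ therefore has the same characteristic polynomial on $W_{k-1}^0$ and on $W_{k-1}^1$. Let $b_0$ and $b_1$ be the dimensions of its fixed subspaces in these two spaces. They are both zero or both positive. By \eqref{eq:PV} for $j=k-1$, both $\K$-groups have rank $\rho=b_0+b_1$. So $\rho\ne1$.

Assume $\rho=0$. We claim that $M_1,\dots,M_k$ have no common non-zero fixed vector in $\Q^{\Lambda^0}$. Such a vector would survive in the localization $W_0^0$. Suppose that $W_j^*$ has a non-zero vector fixed by $\alpha_{j+1},\dots,\alpha_k$. By \eqref{eq:PV}, a quotient of $W_{j+1}^*$ has a non-zero vector fixed by $\alpha_{j+2},\dots,\alpha_k$. Decomposing into joint generalized eigenspaces, we see that $W_{j+1}^*$ has one too. Induction gives $W_k^*\ne0$, a contradiction.

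Thus $(1,\dots,1)$ is not among the finitely many joint eigenvalues of $M_1,\dots,M_k$. Hence there is an integer $t$ for which
\[
s=\sum_{j=1}^kt^{j-1}(M_j-1)
\]
has non-zero determinant. Replacing $M_1-1$ by $s$ is an invertible integral change of the $k$ operators, so it does not change the Koszul complex up to isomorphism. As $s$ is injective, this complex is quasi-isomorphic to the Koszul complex of the other $k-1$ operators on the finite group $Q=\coker s$. Its homology groups $H_p$ are therefore finite, and
\[
\prod_p|H_p|^{(-1)^p}=|Q|^{\sum_p(-1)^p\binom{k-1}{p}}=1.
\]
The differentials in \ref{G5} reverse the parity of the total degree, so this alternating product is the same on every page. On the last page it equals $|\K_0|/|\K_1|$.
\end{proof}

The next lemma replaces Lemma~\ref{lem:koszul}. In it, $\Z/0$ means $\Z$.

\begin{lemma}\label{lem:factor}
Let $f_1,\dots,f_l$ and $g_1,\dots,g_m$, with $l,m\ge1$, be monic polynomials in $\Z[t]$ such that $f_1\cdots f_l=g_1\cdots g_m$. Let $\beta$ and $\gamma$ be the numbers of $f_i$ and of $g_j$, respectively, that vanish at $0$. There is a finitely generated free abelian group $N$ with two commuting endomorphisms whose Koszul homology is
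\[
H_0\cong\bigoplus_j\Z/g_j(0),\qquad H_1\cong\Z^\gamma\oplus\bigoplus_i\Z/f_i(0),\qquad H_2\cong\Z^\beta.
\]
\end{lemma}

\begin{proof}
For monic $f$, the module $R(f)=\Z[t]/(f)$ is finitely generated and free over $\Z$. Multiplication by $t$ on $R(f)$ has cokernel $\Z/f(0)$. Its kernel is isomorphic to $\Z$ if $f(0)=0$, and is zero otherwise.

Let $F$ be the common product, and put
\[
N'=\bigoplus_{i=1}^{l-1}R(f_1\cdots f_i),\quad N''=\bigoplus_{j=1}^{m-1}R(g_1\cdots g_j),\quad N=N'\oplus R(F)\oplus N''.
\]
Note that $R(1)=0$. The quotient maps $R(f_1\cdots f_i)\to R(f_1\cdots f_{i-1})$, for $1\le i\le l$, combine to a surjection $\pi\colon N'\oplus R(F)\to N'$ with kernel isomorphic to $\bigoplus_iR(f_i)$. The maps $R(g_1\cdots g_{j-1})\to R(g_1\cdots g_j)$ given by multiplication by $g_j$, for $1\le j\le m$, combine to an injection $\iota\colon N''\to R(F)\oplus N''$ with cokernel $\bigoplus_jR(g_j)$.

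Let $s_1$ be multiplication by $t$ on $N$, let $s_2=\pi\oplus\iota\colon N\to N$, and put $a_i=1+s_i$. These maps commute because $s_2$ is $\Z[t]$-linear. The Koszul complex is the mapping cone of $s_1$ acting on the complex $N\xrightarrow{s_2}N$. Hence $H_0=\coker(t\mid\coker s_2)$ and $H_2=\ker(t\mid\ker s_2)$, and there is an exact sequence
\[
0\to\coker(t\mid\ker s_2)\to H_1\to\ker(t\mid\coker s_2)\to0.
\]
It splits because its last term is $\Z^\gamma$. The formulas follow.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $G_0,G_1$ be abelian groups and let $g\in G_0$. The following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item there is a finite $2$-graph $\Lambda$ such that $C^*(\Lambda)$ is a Kirchberg algebra with $(\K_0,[1],\K_1)\cong(G_0,g,G_1)$;
\item for some $k\ge2$, there is a finite $k$-graph whose algebra has $\K$-groups $(G_0,G_1)$;
\item $G_0$ and $G_1$ are finite of the same order, or are finitely generated of the same rank $\rho\ge2$.
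\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:finite}, it remains to show that (3) implies (1). For a positive integer $n=\prod_pp^{n_p}$, put $h_n=\prod_p(t+p)^{n_p}$. Then $h_n$ is monic, $h_n(0)=n$ and $h_{nn'}=h_nh_{n'}$. Write the torsion subgroups of $G_0$ and $G_1$ as
\[
T_0=\bigoplus_j\Z/c_j,\qquad T_1=\bigoplus_i\Z/d_i,
\]
each with at least one, possibly trivial, summand. Let $c=|T_0|$ and $d=|T_1|$.

If the groups are finite, then $c=d$. Lemma~\ref{lem:factor}, applied to $\prod_ih_{d_i}=\prod_jh_{c_j}$, gives $(H_0,H_1,H_2)\cong(G_0,G_1,0)$.

If $\rho\ge2$, we use two factorizations of $t^{\rho-1}h_ch_d$. The first consists of the polynomials $h_{d_i}$, the polynomial $th_c$, and $\rho-2$ copies of $t$. The second consists of the polynomials $h_{c_j}$ and the polynomial $t^{\rho-1}h_d$. Here $\beta=\rho-1$ and $\gamma=1$, so
\[
H_0\cong T_0\oplus\Z,\qquad H_1\cong T_1\oplus\Z^\rho,\qquad H_2\cong\Z^{\rho-1}.
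\]
Every element of $\Z^\rho$ lies in a direct summand of rank one. So in both cases $G_1\cong H_1$, and there is an isomorphism $G_0\cong H_0\oplus H_2$ that carries $g$ into $H_0$.

Let $n\in N$ represent the image of $g$. Extend $a_1,a_2$ by zero to $N\oplus\Z$. This does not change the Koszul homology, and $(n,1)$ represents the same class as $n$. The vector $(n,1)$ is primitive, and the automorphisms of a finitely generated free abelian group act transitively on its primitive vectors. Hence $N\oplus\Z$ has a basis $V$ with $\sum_{v\in V}v=(n,1)$.

Apply Lemma~\ref{lem:positive}, with $X$ a point. We get a finite $2$-graph whose algebra is a Kirchberg algebra. The map $q$ sends the sum of all its vertices to $\sum_{v\in V}v$. By \ref{G5}, its invariant is $(G_0,g,G_1)$.
\end{proof}

\begin{corollary}\label{cor:unital}
A unital UCT Kirchberg algebra $A$ is isomorphic to the algebra of a finite $k$-graph for some $k\ge1$ if and only if $\K_0(A)$ and $\K_1(A)$ are finitely generated of the same rank $\rho$ and at least one of the following holds:
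\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\K_1(A)$ is free;
\item $\rho\ge2$;
\item $\rho=0$ and $|\K_0(A)|=|\K_1(A)|$.
\end{enumerate}
One can then always take $k\le2$.
\end{corollary}

\begin{proof}
For $k=1$ the $\K$-groups are the cokernel and kernel of a square integer matrix. So they are finitely generated of equal rank, and (1) holds. Conversely, all such groups occur, with any unit class, by \cite[Theorem~5.5]{ABK} for the one-point space; this case is already in~\cite{EKTW}. The case $k\ge2$ is Theorem~\ref{thm:finite}. The Kirchberg--Phillips theorem converts isomorphisms of invariants into isomorphisms of algebras.
\end{proof}

For example, the stable UCT Kirchberg algebras with $\K$-groups $(\Z/2,\Z/3)$ and $(\Z,\Z\oplus\Z/2)$ are $2$-graph algebras, but neither is stably isomorphic to the algebra of a finite $k$-graph for any $k$.

\begin{thebibliography}{99}

\bibitem{ABK} S.~E. Arklint, R.~Bentmann and T.~Katsura, \emph{The K-theoretical range of Cuntz--Krieger algebras}, J. Funct. Anal. \textbf{266} (2014); arXiv:1309.7162.

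\bibitem{Ba} S.~Barlak, \emph{On the spectral sequence associated with the Baum--Connes conjecture for $\Z^n$}, preprint (2015).

\bibitem{Be} R.~Bentmann, \emph{Extensions of Cuntz--Krieger algebras}, arXiv:1511.09463.

\bibitem{BM} R.~Bentmann and R.~Meyer, \emph{A more general method to classify up to equivariant KK-equivalence}, Doc. Math. \textbf{22} (2017).

\bibitem{BH} M.~Boyle and D.~Handelman, \emph{Algebraic shift equivalence and primitive matrices}, Trans. Amer. Math. Soc. \textbf{336} (1993).

\bibitem{BCS} J.~H. Brown, L.~O. Clark and A.~Sierakowski, \emph{Purely infinite $C^*$-algebras associated to \'etale groupoids}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

\bibitem{BP} L.~G. Brown and G.~K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991).

\bibitem{DM} M.~Dadarlat and R.~Meyer, \emph{E-theory for $C^*$-algebras over topological spaces}, J. Funct. Anal. \textbf{263} (2012).

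\bibitem{DPS} R.~J. Deeley, I.~F. Putnam and K.~R. Strung, \emph{Orbit-breaking in Deaconu--Renault groupoids and models for UCT Kirchberg algebras}, arXiv:2609.31883.

\bibitem{EKTW} S.~Eilers, T.~Katsura, M.~Tomforde and J.~West, \emph{The ranges of K-theoretic invariants for nonsimple graph algebras}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{Ev} D.~G. Evans, \emph{On the K-theory of higher rank graph $C^*$-algebras}, New York J. Math. \textbf{14} (2008).

\bibitem{ES} S.~Evington and P.~Sibbel, \emph{Principal groupoid models for stable UCT Kirchberg algebras}, arXiv:2605.30147.

\bibitem{Ga} J.~Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

\bibitem{Gr} P.~Green, \emph{The local structure of twisted covariance algebras}, Acta Math. \textbf{140} (1978).

\bibitem{Ka} T.~Katsura, \emph{A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras IV, pure infiniteness}, J. Funct. Anal. \textbf{254} (2008).

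\bibitem{Ki} E.~Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $C^*$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Non-simple purely infinite $C^*$-algebras}, Amer. J. Math. \textbf{122} (2000).

\bibitem{KP} A.~Kumjian and D.~Pask, \emph{Higher rank graph $C^*$-algebras}, New York J. Math. \textbf{6} (2000).

\bibitem{MN} R.~Meyer and R.~Nest, \emph{$C^*$-algebras over topological spaces: the bootstrap class}, M\"unster J. Math. \textbf{2} (2009).

\bibitem{PRW} D.~Pask, I.~Raeburn and N.~A. Weaver, \emph{A family of $2$-graphs arising from two-dimensional subshifts}, Ergodic Theory Dynam. Systems \textbf{29} (2009).

\bibitem{PSS} D.~Pask, A.~Sierakowski and A.~Sims, \emph{Real rank and topological dimension of higher-rank graph algebras}, Indiana Univ. Math. J. \textbf{66} (2017).

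\bibitem{Ph} N.~C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. \textbf{5} (2000).

\bibitem{RSY} I.~Raeburn, A.~Sims and T.~Yeend, \emph{Higher-rank graphs and their $C^*$-algebras}, Proc. Edinb. Math. Soc. \textbf{46} (2003).

\bibitem{Ri} M.~A. Rieffel, \emph{Connes' analogue for crossed products of the Thom isomorphism}, Contemp. Math. \textbf{10} (1982).

\bibitem{RS} G.~Robertson and T.~Steger, \emph{Asymptotic K-theory for groups acting on $\tilde A_2$ buildings}, Canad. J. Math. \textbf{53} (2001).

\bibitem{Ro} M.~R{\o}rdam, \emph{Classification of extensions of certain $C^*$-algebras by their six term exact sequences in K-theory}, Math. Ann. \textbf{308} (1997).

\bibitem{RSS} E.~Ruiz, A.~Sims and A.~P.~W. S{\o}rensen, \emph{UCT-Kirchberg algebras have nuclear dimension one}, Adv. Math. \textbf{279} (2015).

\bibitem{Sp} J.~Spielberg, \emph{Graph-based models for Kirchberg algebras}, J. Operator Theory \textbf{57} (2007).

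\bibitem{Sz} W.~Szyma\'nski, \emph{The range of K-invariants for $C^*$-algebras of infinite graphs}, Indiana Univ. Math. J. \textbf{51} (2002).

\bibitem{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\end{thebibliography}

\end{document}
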